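# Equitable majority rules from a bounded lottery: a counterexample to the Neumann–Praeger conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bubboloni and Gori reduced the existence of symmetric majority rules to a condition on permutation groups. When there are many alternatives, no single neutral rule gives all voters the same role. We show that, for infinitely many electorate sizes, a lottery over a bounded number of neutral majority rules does so, with a bound independent of the numbers of voters and alternatives. This follows from our main theorem, which disproves the Neumann–Praeger conjecture on covering subgroups, even for soluble groups. It also yields infinite Kronecker towers over every number field.

## 1. The problem and the results

Consider $h\ge2$ voters and $n\ge2$ alternatives. Call a rule *admissible* if it is a neutral, reversal symmetric, minimal majority rule in the sense of Bubboloni and Gori [BG]. The group $S_h$ acts on admissible rules by renaming voters. Theorems 7, 11 and 12 of [BG] give the following criterion.

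> **(BG)** A group $V\le S_h$ fixes an admissible rule if and only if no element of $V$ has all its cycle lengths divisible by one prime $\pi\le n$. If this condition fails, $V$ fixes no neutral rule.

The question behind [BG] is how much symmetry among voters is compatible with neutrality and a definite outcome. Voters have identical roles, called *equity* in [B+], when the symmetry group is transitive. Every transitive group of degree $h\ge2$ contains a fixed-point-free element of prime-power order [FKS]. Hence no neutral rule is equitable when $n\ge h$.

One remedy is to draw the rule by lot. Let $t(h)$ be the least number such that, for every $n$, some nonempty set of at most $t(h)$ admissible rules is invariant under a transitive subgroup of $S_h$.

Drawing a president gives $t(h)\le h$. By (BG), invariance under an $h$-cycle requires at least $h$ rules when $n\ge h$. Thus full anonymity requires $h$ rules, and $t(h)=h$ for prime $h$. Must $t(h)$ tend to infinity?

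A positive answer would imply the following conjecture (see the proof of Theorem 2).

> **Neumann–Praeger conjecture** ([P]; Kourovka Notebook, Problem 11.71). There is a function $f$ such that, whenever $G$ is finite, $U\le N\trianglelefteq G$ and $N=\bigcup_{g\in G}U^g$, we have $|N:U|\le f(|G:N|)$.

**Previous results.** To my knowledge the conjecture was open. The strongest results I know are the following; references are from memory.

- If $|G:N|\le2$, then $U=N$ (Jordan; Saxl [S]).
- If $|G:N|=3$, then $|N:U|\le10$ [CGS].
- The index $|N:U|$ is bounded in terms of $|G:N|$ and the number of $G$-chief factors of $N$ ([P], with a corrected proof in [FHS]).
- A stronger conjecture, concerning derangement graphs, holds for innately transitive groups [FPS].
- If one allows boundedly many subgroups that need not be conjugate under automorphisms, their conjugates can cover a group while all their indices are arbitrarily large [CS].

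**Theorem 1.** *The Neumann–Praeger conjecture is false. For every prime $\ell\ge17$ there are a power $b$ of $\ell$ and finite soluble groups $G_j$, with subgroups $U_j\le N_j\trianglelefteq G_j$, such that*
$$|G_j:N_j|=b,\qquad N_j=\bigcup_{g\in G_j}U_j^g,\qquad |N_j:U_j|\longrightarrow\infty .$$

**Theorem 2.** *With $\ell,b$ as above, $t(h)\le b$ for infinitely many $h$. For each of these $h$, one transitive group works for all $n$. When $n<\ell$, this group fixes a single admissible rule.*

**Corollary 3.**

1. *There are transitive groups of arbitrarily large degree whose derangement graphs have chromatic number at most $b$.*
2. *Every number field $k$ has an infinite tower of finite extensions $k\subset K_0\subsetneq K_1\subsetneq\cdots$ that are all Kronecker equivalent over $k$. That is, for each $j$, the primes of $k$ having a degree-one factor in $K_j$ are, with finitely many exceptions, those having one in $K_0$.*

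Part 1 shows that the degree is not bounded in terms of the clique number, answering a question of [MRS, FPS]. Part 2 answers a question going back to Jehne [J].

**Method.** We repeatedly enlarge a group while shrinking a subgroup whose conjugates must cover a prescribed set. Each step uses up certain abelian groups, called selectors. The central result, Proposition 7, turns about $K^2$ selectors into about $K^3$ selectors for the next prime, so the process never stops.

## 2. Three moves

A *pair* $(\Lambda,\Delta)$ consists of a finite group and a subset. We allow three moves.

- **Extend:** pass to $(V\rtimes\Lambda,V\Delta)$, where $V$ is a finite $\Lambda$-module.
- **Restrict:** pass to $(\Lambda',\Delta')$, where $\Delta'\subseteq\Lambda'\le\Lambda$ and every element of $\Delta$ is $\Lambda$-conjugate into $\Delta'$.
- **Quotient:** pass to the image of the pair in a quotient of $\Lambda$.

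Write $\Rightarrow$ for a finite sequence of moves. Its *index* is the product of the indices $|\Lambda:\Lambda'|$ of its restrictions.

A *realization* of $(\Lambda,\Delta)$ consists of a finite group $G$, subgroups $N\trianglelefteq G$ and $Q\le G$, and a surjection $\pi:Q\to\Lambda$, such that every element of $N$ is $G$-conjugate into $\pi^{-1}(\Delta)$.

**Lemma 1.** *A realization can be carried along any sequence of moves. The group $G$ changes only by split extensions with abelian kernel, and $N$ is replaced by its full preimage. The new $Q$ lies in the preimage of the old one, and $|G:Q|$ is multiplied by the index of the sequence.*

*Proof.* For a restriction, replace $Q$ by $\pi^{-1}(\Lambda')$. For a quotient, compose $\pi$ with the quotient map.

For an extension, let $Y=\operatorname{Coind}_Q^G V$. Evaluation at the identity is a surjective $Q$-map $Y\to V$. Use $Y\rtimes G$, $Y\rtimes N$, $Y\rtimes Q$, and the resulting surjection $Y\rtimes Q\to V\rtimes\Lambda$. An element of $G$ that conjugates $x\in N$ into $\pi^{-1}(\Delta)$ conjugates all of $Yx$ into the preimage of $V\Delta$. ∎

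**Lemma 2 (exchange).** *Let $\Delta\subseteq H\le\Lambda$. Let $V$ be a finite $\Lambda$-module and $u:V\to B$ a surjective map of $H$-modules. Suppose that for all $\delta\in\Delta$ and $v\in V$ there is $g\in C_\Lambda(\delta)$ with*
$$u(gv)\in(\delta-1)B.$$
*Then $(\Lambda,\Delta)\Rightarrow(B\rtimes H,\Delta)$, with index $|\Lambda:H|$.*

*Proof.* Extend by $V$ and conjugate each $(v,\delta)$ to $(gv,\delta)$. Restrict to $V\rtimes H$ and factor out $\ker u$. Finally, $(u(gv),\delta)$ is $B$-conjugate to $(0,\delta)$. ∎

When $H$ is obtained from $\Lambda$ by deleting some factors, we say that these factors are *spent*.

## 3. Primes and selectors

We use one result from analytic number theory. By [APR, Proposition 10], there is $c>0$ such that, for every $x>10$, some positive integer $M<x^2$ is divisible by $p-1$ for at least $\exp(c\log x/\log\log x)$ primes $p$. In particular, for $y\ge2$, one can obtain $y$ such primes with $\log M=O((\log y)^2)$.

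**Lemma 3.** *There are distinct odd primes $p_1=\ell,p_2,\ldots$ such that*
$$\sum_i\frac1{p_i}\le\frac18,\qquad M_i:=\operatorname{lcm}(p_1-1,\ldots,p_i-1)=e^{o(i)}.$$

*Proof.* After $p_1$, choose the primes in blocks. Block $j\ge0$ consists of $2^j$ new primes exceeding $32\cdot4^j$, taken from the quoted result with $y=34\cdot4^j$. The reciprocal sum is at most $1/17+1/16$, and $\log M_i=O((\log 2i)^3)$. ∎

At *level $i\ge1$* we use the following notation.

- $m=p_1\cdots p_i$ and $p=p_{i+1}$.
- $O=\mathbb Z_p[\zeta_m]$ is the unramified local ring obtained by adjoining a primitive $m$-th root of unity. Its residue field is $\mathbb F_q$, and $C=\langle\zeta_m\rangle\le O^\times$.
- $J=4p^2$, and $d$ is the least power of $2$ with $d\ge4(J+2)$.
- $F=\mathbb F_{q^d}$, and $T\le F^\times$ has order $(q^d-1)/(q-1)$.

Since $q\equiv1\pmod m$, we have $|T|\equiv d\pmod m$. Hence $\gcd(|T|,m)=1$.

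Let $C$ act on the group $T^C$ of $C$-indexed tuples by $(\gamma t)_c=t_{c\gamma}$. Fix a generator $\gamma$ of $C$. The **selector** at level $i$ is
$$A=A_i=\ker\bigl(\Phi_m(\gamma):T^C\to T^C\bigr)\cong(\mathbb Z/|T|)[X]/(\Phi_m),$$
where $\Phi_m$ is the cyclotomic polynomial.

Recall that a *Galois ring* is a finite unramified local extension of $\mathbb Z/s^j$, with $s$ prime. The Chinese remainder theorem and Hensel's lemma give:

> **(S)** $A$ is a direct sum of at most $m\log_2|T|$ Galois rings $S$, each of order at most $|T|^{M_i}$. On each summand, $C$ acts through a character $C\to S^\times$ that remains faithful in the residue field.

**Lemma 4 (selection).** *For each $c\in C$, let $Y_c\subseteq F$ be a nonempty affine $\mathbb F_q$-subspace of codimension at most $J$. Then some $t\in A$ satisfies $t_c\in Y_c$ for all $c$.*

*Proof.* For a character $w$ of $T$ and a nontrivial additive character $\epsilon$ of $F$,
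$$\Bigl|\sum_{t\in T}w(t)\epsilon(t)\Bigr|\le q^{d/2},$$
because this sum is an average of Gauss sums. Expanding the indicator of $Y_c$ in additive characters gives
$$|T\cap Y_c|\ge q^{d-1-J}-q^{d/2}\ge q^{3d/4},\qquad
\Bigl|\sum_{t\in T\cap Y_c}w(t)\Bigr|\le q^{d/2}\quad(w\ne1).$$

Choose the $t_c\in T\cap Y_c$ independently and uniformly. For a character $w$ of $T^C$, let $|w|$ be the number of its nontrivial coordinates. Orthogonality gives
$$|A^\perp|\Pr(t\in A)\ge1-\sum_{1\ne w\in A^\perp}q^{-d|w|/4}.$$

The group $A^\perp$ is the image of $\Phi_m$ evaluated at the dual shift. Its elements therefore satisfy the recurrence with monic polynomial $(X^m-1)/\Phi_m$. So they are determined by any $m-\varphi(m)$ consecutive coordinates.

By Lemma 3, $m-\varphi(m)\le m/8$, so there are eight disjoint intervals of this length. Let $|w|_j$ count the nontrivial coordinates in the $j$-th interval. The arithmetic–geometric mean inequality gives
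$$\sum_{1\ne w\in A^\perp}q^{-d|w|/4}
\le\frac18\sum_{j=1}^8\sum_{1\ne w\in A^\perp}q^{-2d|w|_j}
\le(1+|T|q^{-2d})^m-1<1,$$
since $|T|<q^d$ and $m<q$. Thus $\Pr(t\in A)>0$. ∎

## 4. Solving $p$-adic equations with selectors

Let $\widetilde O$ be the unramified extension of $O$ with residue field $F$, and let $\operatorname{Tr}:\widetilde O\to O$ be the trace. Identify $T$ with its Teichmüller lift. Choose $\theta\in\widetilde O$ whose residue generates $F$ over $\mathbb F_q$. Put
$$L=\widetilde O^{\,C},\qquad \tau(v)=\sum_{c\in C}\operatorname{Tr}(v_c).$$

An $O$-linear map $\iota:O^e\to\widetilde O$ makes $L$ a module for $(A\times O^e)\rtimes C$, where $C$ acts on $O^e$ by scalars:
$$((t,x)v)_c=t_c\exp(pc\,\iota(x))v_c,\qquad(\gamma v)_c=v_{c\gamma}.$$
The surjection $\tau:L\to O$ is $C$-invariant. The subgroup $p^jO^e$ acts trivially modulo $p^{j+1}$. Since $p$ is odd,
$$\tau((t,x)v)=\sum_c\operatorname{Tr}(t_cv_c)+p\sum_c c\operatorname{Tr}(t_c\iota(x)v_c)+p^2R(x),\tag{1}$$
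where $R$ is $O$-valued and $1$-Lipschitz.

We use Hensel's lemma in the following form. Suppose that
$$f(x)=f(0)+pDx+p^2R(x)$$
maps $O^e$ to $O^r$, where $D$ is $O$-linear and surjective modulo $p$, and $R$ is integral and $1$-Lipschitz. Then $f$ takes every value in $f(0)+pO^r$. Indeed, if $D'$ is a right inverse of $D$, the map $z\mapsto y-pR(D'z)$ is a contraction for every $y\in O^r$.

**Lemma 5.**

**(a)** *Take $\iota(x)=\theta x$ on $O$. For every $v\in L$ there is $g\in A\times O$ with $\tau(gv)=0$.*

**(b)** *Take $\iota(x)=\sum_{j=1}^J\theta^jx_j$ on $O^J$, and let $\rho=2p-2$. For any $v_1,\ldots,v_\rho\in L$ there are $t\in A$ and $x\in O^J$ such that, for all $j$,*
$$\tau(tv_j)\equiv0\pmod p,\qquad\tau((t,x)v_j)=0.$$

**(c)** *For $e\ge1$, let $A^e\times O^{e+1}$ act on $L^e$, using on the $j$-th summand the $j$-th selector and $\iota_j(x_0,\ldots,x_e)=\theta x_j+\theta^2x_0$. Define*
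$$u(v)=(\tau(v_1),\ldots,\tau(v_e)),\qquad u_0(v)=\sum_j\tau(\theta^3v_j).$$
*Then $(u_0,u):L^e\to O^{e+1}$ is surjective. Suppose that all $v_j\ne0$, and let $\nu$ be maximal with $v\in p^\nu L^e$. For every $y\in p^{\nu+1}O$ there is $g\in A^e\times O^{e+1}$ with*
$$u(gv)=0,\qquad u_0(gv)=y.$$

*Proof.* All trace conditions imposed below are modulo $p$. Since the trace form is nondegenerate, Lemma 4 lets us prescribe the functional $z\mapsto\operatorname{Tr}(t_cz)$ on any subspace of $F$ of dimension at most $J$, simultaneously for all $c$.

(a) We may assume $v\ne0$. After dividing by a power of $p$, some $v_{c_0}$ is a unit. Choose $t$ so that all $\operatorname{Tr}(t_cv_c)$ and $\operatorname{Tr}(t_c\theta v_c)$ vanish, except that $\operatorname{Tr}(t_{c_0}\theta v_{c_0})=1$. Apply (1) and Hensel's lemma.

(b) The vectors lie in a direct summand of $L$ of rank $\rho$, so we may assume that they form a basis of it. Let $Y\le F^C$ be its reduction modulo $p$, with coordinate projections $Y_c$. Choose $C_0\subseteq C$, of size at most $\rho$, such that $Y$ embeds in $\bigoplus_{c\in C_0}Y_c$.

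Set $\alpha_0=1$. Successively choose nonzero $\alpha_1,\ldots,\alpha_\rho$ in the image of $\iota$ modulo $p$, so that $\sum_j\alpha_jY_c$ is a direct sum for each $c\in C_0$. A forbidden choice has the form $z/y$, where $z$ lies in the sum already constructed for some $c$, and $0\ne y\in Y_c$. There are at most $\rho q^{\rho^2+\rho}<q^J$ forbidden choices, so this is possible.

Extend a basis $\lambda_1,\ldots,\lambda_\rho$ of $Y^*$ to functionals $\sum_{c\in C_0}\lambda_{j,c}$ on $\bigoplus_{c\in C_0}Y_c$. Set $\lambda_{j,c}=0$ if $j=0$ or $c\notin C_0$. Choose $t$ with
$$c\operatorname{Tr}(t_c\alpha_jy)=\lambda_{j,c}(y)\qquad(y\in Y_c,\ 0\le j\le\rho).$$
For each $c$ these are at most $\rho(\rho+1)\le J$ consistent conditions. By (1), the map $x\mapsto(\tau((t,x)v_j))_j$ vanishes modulo $p$, and its linear part $D$ is surjective modulo $p$. Hensel's lemma applies.

(c) Surjectivity follows from the independence of $1,\theta^3$ modulo $p$.

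Write $v_j=p^{\nu_j}v'_j$, and choose $c_j$ with $v'_{j,c_j}$ a unit. Choose $j_0$ with $\nu_{j_0}=\nu$. Make all the numbers
$$c\operatorname{Tr}(t^{(j)}_c\theta^kv'_{j,c}),\qquad0\le k\le5,$$
vanish, except that they equal $1$ in these two cases:

- $c=c_j$ and $k=1$;
- $j=j_0$, $c=c_{j_0}$ and $k=5$.

For $g=(t,x)$ put $f_0(x)=p^{-\nu}u_0(gv)$ and $f_j(x)=\tau(gv'_j)$. By (1), $f(0)\equiv0\pmod p$, and the linear part $D$ of $f$ is the identity modulo $p$. Hence $f$ takes every value in $pO^{e+1}$. ∎

## 5. Changing characteristic

For a commutative ring $R$, let $\operatorname{He}(R)$ be the Heisenberg group $R^3$ with multiplication
$$(x,y,z)(x',y',z')=(x+x',y+y',z+z'+xy').$$
A unit $c$ acts on it by $(x,y,z)\mapsto(cx,cy,c^2z)$.

**Lemma 6.** *Let $k>1$ be odd and let $p\mid k$ be prime. Put $Z=\mathbb Z[\zeta_k]$ and $\mu=\langle\zeta_k\rangle$. For an integer $\sigma\ge2$, put*
$$I=4\sigma^2,\qquad a=7k^2\sigma,\qquad P=\operatorname{He}(Z/p^aZ)^I.$$
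*Let $S$ be a Galois ring with $|S|\le\sigma$ whose residue field has order $1$ modulo $k$. Then there are a finite $S[P\rtimes\mu]$-module $V$ and a $\mu$-invariant $S$-linear surjection $u:V\to S$ such that every $P$-orbit in $V$ meets $\ker u$.*

*Proof.* **A box with small projections.** Write $\operatorname{tr}$ for the trace $Z\to\mathbb Z$. Divide it by a positive integer to obtain a surjection $\beta:Z\to\mathbb Z$.

For $1\ne c\in\mu$, the element $z_c=\operatorname{tr}(1)-\operatorname{tr}(c)c^{-1}$ satisfies
$$\beta(cz_c)=0,\qquad0<\beta(z_c)\le k^2.$$
Here we used $|\operatorname{tr}(c)|<\operatorname{tr}(1)$, which holds because $c\ne\pm1$. Multiplying the $z_c$ by positive integers, we may arrange that all $\beta(z_c)$ equal one integer $g_0\le k^{2k}$.

List the nonidentity elements of $\mu$ as $c_1,\ldots,c_{k-1}$. Put $\lambda=2k\sigma^2$ and
$$\mathcal B=\Bigl\{\sum_{j=1}^{k-1}n_j\lambda^{j-1}z_{c_j}:0\le n_j<\lambda\Bigr\}.$$
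Then $|\mathcal B|=\lambda^{k-1}$, and $\beta$ maps $\mathcal B$ bijectively onto $g_0\{0,\ldots,|\mathcal B|-1\}$. Moreover,
$$|\beta(c\mathcal B)|\le|\mathcal B|/\lambda\qquad(c\ne1).$$

Call an $S$-valued function $f$ on a translate of $\mathcal B$ *good* if
$$t\longmapsto f(t)+\sum_{c\ne1}f_c(\beta(ct))$$
has a zero for every choice of functions $f_c:\mathbb Z\to S$. By a union bound, a uniformly random $f$ fails to be good with probability at most
$$\sigma^{k|\mathcal B|/\lambda}(1-1/\sigma)^{|\mathcal B|}\le e^{-|\mathcal B|/(2\sigma)}.\tag{2}$$

**Choice of functionals.** Let $\widetilde S=S[\omega]$ be the unramified extension generated by a primitive $p^a$-th root of unity. Its degree $D$ is the order of $q_S$ modulo $p^a$, where $q_S$ is the size of the residue field of $S$. Since
$$v_p(q_S^D-1)=v_p(q_S-1)+v_p(D),$$
we have $D\ge p^a/\sigma\ge g_0|\mathcal B|$.

Every integer interval of length $g_0|\mathcal B|$ is tiled by translates of $\beta(\mathcal B)$. Hence there are at least $D/(2|\mathcal B|)$ translates of $\mathcal B$ whose $\beta$-images are disjoint subsets of $\{0,\ldots,D-1\}$.

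Fix a unit $\alpha\in\widetilde S$, and choose an $S$-linear map $w:\widetilde S\to S$ uniformly at random. The elements $\alpha\omega^j$, for $0\le j<D$, form a basis, so their images are independent and uniform. By (2), the probability that
$$t\mapsto w(\alpha\omega^{\beta(t)})$$
is good on none of our translates is at most $e^{-D/(4\sigma)}$.

Now $\sigma^De^{-ID/(4\sigma)}<1$. Therefore there are $w_1,\ldots,w_I$ such that, for every unit $\alpha$, some $w_j$ gives a good function on some translate. Such a $w_j$ is surjective, as one sees by taking constant functions $f_c$.

**The module.** Write elements of $P$ as $(x,y,z)$, with $x,y,z\in(Z/p^a)^I$. Let $V$ consist of the tuples $(v_c)_{c\in\mu}$ of functions $(Z/p^a)^I\to\widetilde S$. Define
$$((x,y,z)v)_c(\xi)=\omega^{\beta(c^2\sum_jz_j+c\,y\cdot\xi)}v_c(\xi+cx),\qquad(\gamma v)_c=v_{c\gamma}.$$
This is an action of $P\rtimes\mu$. With $e_j$ the standard basis vectors, put
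$$u(v)=\sum_{c\in\mu}\sum_{j=1}^Iw_j(v_c(e_j)).$$
This map is $\mu$-invariant and surjective.

Let $v\ne0$. It is a multiple, by a power of the residue characteristic, of a tuple having a unit value. It suffices to treat that tuple. By $\mu$-invariance, we may assume that $\alpha=v_1(\xi)$ is a unit for some $\xi$.

Choose $j$ as above for this $\alpha$, and take $g=(\xi-e_j,\,te_j,\,0)$. Then
$$u(gv)=w_j(\alpha\omega^{\beta(t)})+\sum_{c\ne1}f_c(\beta(ct))$$
for suitable functions $f_c$, with all constant terms absorbed into one of them. By goodness, this vanishes for some $t$. ∎

## 6. Amplification

**Proposition 7.** *Let $A,C$ belong to level $i$, and $A',C'$ to level $i+1$. There are numbers $\kappa_i\ge1$, with $\log\kappa_i\le e^{o(i)}$, such that for every integer $K\ge\kappa_i$,*
$$(A^{7K^2}\rtimes C,\ C)\ \Rightarrow\ \bigl((A')^{\lfloor K^3/\kappa_i\rfloor}\rtimes C',\ C'\bigr)$$
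*with index greater than $1$.*

*Proof.* Use (S) at level $i+1$ to obtain integer bounds $\nu$ and $\sigma$ for the number and size of the summands of $A'$. Take $Z,\mu,I,a$ from Lemma 6 with $k=mp$, and put
$$\kappa_i=16JmIa\nu.$$
The primes $p_1,\ldots,p_{i+2}$ are at most $M_{i+2}+1$. The definitions of $q,d,T$ then give $\log\sigma=O(M_{i+2}^5)$. Thus $\log\kappa_i$ is bounded by a polynomial in $i$ and $M_{i+2}$, and Lemma 3 gives the stated estimate.

Put $E=O/p^{2K}$. A *stage* is a pair of the form
$$\Lambda=(A^r\times E^e\times P)\rtimes H,\qquad\Delta\subseteq H,$$
together with a surjective homomorphism $\chi:H\to C$ and a homomorphism $\psi:H\to\mathbb F_p$. The group $H$ normalizes $P$ and acts on each $A$ and $E$ through $\chi$. We require:

> $(*)$ If $\delta\in\Delta$, $\chi(\delta)=1$ and $\psi(\delta)=0$, then $\delta$ centralizes $P$.

We extend $\chi$ and $\psi$ to semidirect products by making them trivial on the added factors. A suffix $(\chi)$ means that a module is twisted by the scalar character $\chi$.

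Initially $H=C$, $\chi$ is the identity, $\psi=0$ and $P=1$.

### Preparation

Spending one selector and one factor $O/p^j$ produces a factor $O/p^{j+1}$. To see this, apply Lemma 2 to
$$\tau:(L/p^{j+1}L)(\chi)\to(O/p^{j+1})(\chi).$$
If $\chi(\delta)\ne1$, then $\delta-1$ is invertible on the target, and we take $g=1$. If $\chi(\delta)=1$, then $\delta$ centralizes the spent factors, and Lemma 5(a) supplies $g$.

Starting from $j=0$, we obtain $E^{2K}$ by spending $4K^2$ selectors. This already has index greater than $1$.

We now perform $K$ rounds. Each round replaces $E^{e+1}$ by $E^e$, where $K\le e<2K$, and adds Heisenberg groups to $P$. A round has four steps.

### Step 1: renewing the factors $E$

Let $V=(L/p^{2K}L)^e(\chi)$, with $e$ selectors and $E^{e+1}$ acting as in Lemma 5(c). Define
$$W=\{v\in V:u_0(v)\equiv0\bmod p^K\},\qquad E^\flat=p^KE^{e+1},$$
and define $w:W\to\mathbb F_q$ by $w(v)=p^{-K}u_0(v)\bmod p$.

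The group $E^\flat\cong(O/p^K)^{e+1}$ acts trivially on $V/p^{K+1}V$ and on $p^KV$. In particular, it preserves $W$ and $w$.

Extend by $V$. We claim that each $(v,\delta)$ with $\delta\in\Delta$ is conjugate to some $(v',\delta)$ satisfying $v'\in W$, $u(v')=0$, and
$$\chi(\delta)\ne1\quad\text{or}\quad w(v')\ne0\quad\text{or}\quad v'\in p^KV.\tag{3}$$

If $\chi(\delta)\ne1$, conjugation by $V$ makes $u$ and $u_0$ both vanish, because $(u_0,u)$ is surjective.

If $\chi(\delta)=1$, then $\delta$ centralizes $A^e\times E^{e+1}$. Lift $v$ to $L^e$ with nonzero components and apply Lemma 5(c). Take $y=0$ if $v\in p^KV$, and $y=p^K$ otherwise. This proves the claim.

We may therefore restrict to
$$\Lambda_1=(A^{r-e}\times P)\rtimes\bigl(W\rtimes(E^\flat\rtimes H)\bigr),$$
with $\Delta_1$ the set of conjugates just chosen.

### Step 2: updating $\psi$

The maps $w$ and $\chi$ define a homomorphism $\Lambda_1\to\mathbb F_q\rtimes C$. Through it, let $\Lambda_1$ act on $M=\mathbb F_q^2$ by
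$$(w,c)(y,z)=(c^{-1}y,\ z+wc^{-1}y).$$

Extend by $M\otimes_OL$, with one further selector acting on $L$. Spend that selector and pass to $M$ along $1\otimes\tau$, as in the proof of Lemma 2. By the congruence in Lemma 5(b), we can arrange that all distinguished elements with $\chi=1$ have $M$-component zero.

Next restrict $M$ to its fixed subgroup $\{0\}\times\mathbb F_q$, which becomes a central direct factor. On the resulting group define the homomorphism
$$\psi_{\rm new}=\psi+\operatorname{Tr}_{\mathbb F_q/\mathbb F_p}(z).$$
For this restriction, choose conjugates as follows.

- If $\chi\ne1$, conjugate by $M$ to make the first coordinate zero.
- If $\chi=1$ and $w\ne0$, conjugation by $(y,0)$ gives $M$-component $(0,-wy)$. Choose $y$ so that $\psi_{\rm new}\ne0$.
- If $\chi=1$ and $w=0$, keep the $M$-component zero.

A distinguished element with $\chi=1$ and $\psi_{\rm new}=0$ must now have $w=0$ and $\psi=0$. By (3) and $(*)$, we obtain:

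> $(**)$ Every distinguished element with $\chi=1$ and $\psi_{\rm new}=0$ centralizes both $E^\flat$ and $P$.

From now on write $\psi$ for $\psi_{\rm new}$.

### Step 3: converting $E^\flat$ into Heisenberg groups

Identify $C\times\mathbb F_p$ with $\mu$, and write $\eta=(\chi,\psi)$.

The ring $Z/p^K$ is a product of at most $m$ rings isomorphic to $R=O[\zeta_p]/p^K$. Fix one factor. We construct $\operatorname{He}(R)$ by two exchanges.

1. First construct $B=R$, with action through $\eta$. Call its coordinate $x$.
2. Then construct $B=R^2$, with coordinates $(y,z)$ and action through $(\eta,\eta^2)$. The factor just constructed acts by $(y,z)\mapsto(y,z+xy)$.

In both cases $B$ is free over $O/p^K$, of rank at most $2p-2$. Spend one selector and $J$ coordinates of $E^\flat$, letting them act on $L/p^KL$ as in Lemma 5(b). Apply Lemma 2 to
$$1\otimes\tau:B\otimes_OL\to B.$$
A distinguished element $\delta$ acts diagonally on $B$. There are three cases.

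- If $\chi(\delta)\ne1$, then $\eta(\delta)-1$ and $\eta(\delta)^2-1$ are units, since $m$ is odd and prime to $p$. Thus $(\delta-1)B=B$.
- If $\chi(\delta)=1$ and $\psi(\delta)\ne0$, then $(\delta-1)B=(\zeta_p-1)B\supseteq pB$. The element $\delta$ centralizes the selector, so the congruence in Lemma 5(b) suffices.
- If $\chi(\delta)=1$ and $\psi(\delta)=0$, then $\delta$ also centralizes the spent coordinates of $E^\flat$, by $(**)$. The exact equality in Lemma 5(b) applies.

So both exchanges are valid.

Call $\operatorname{He}(Z/p^K)^I$, with action through $\eta$, a *batch*. A batch costs at most $2JmI$ coordinates of $E^\flat$ and $2mI$ selectors. Construct $\lfloor K/(2JmI)\rfloor$ batches and add them to $P$. This uses at most $K$ coordinates and $K$ selectors.

### Step 4: returning to a stage

Delete the remaining coordinates of $E^\flat$. This is a valid restriction because all distinguished elements have zero component there.

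Now factor out $W\cap\ker u$. This subgroup is normal, since it is $H$-invariant and centralizes all the other remaining factors. By the surjectivity in Lemma 5(c),
$$W/(W\cap\ker u)\cong E^e.$$

Distinguished elements satisfy $u=0$, so they now lie in the new complement $\mathbb F_q\times H$. Condition $(*)$ holds for the old part of $P$ by $(**)$, and for the new batches because the action is through $\eta$.

We have reached a stage again. The round used at most $e+1+K\le3K$ selectors. Hence $7K^2$ selectors suffice for the preparation and all $K$ rounds.

### Producing the new selectors

After the last round, $(\chi,\psi)$ gives a surjection $\chi':H\to C\times\mathbb F_p\cong C'$. We have $K\lfloor K/(2JmI)\rfloor$ batches. On each, $H$ acts through some homomorphism to $\mu$.

Within one batch, consider the $H$-invariant subgroups
$$P_j=\{(p^{ja}x,\ p^{ja}y,\ p^{2ja}z)\}.$$
For $0\le j<\lfloor K/(2a)\rfloor$, taking $(x,y,z)$ modulo $p^a$ defines an equivariant surjection
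$$P_j\to\operatorname{He}(Z/p^a)^I$$
whose kernel contains $P_{j+1}$.

Let $S$ be any summand of $A'$ in (S). Inflate the module of Lemma 6 along this surjection and the homomorphism $H\to\mu$. Twist it by $H\xrightarrow{\chi'}C'\to S^\times$. Apply Lemma 2, replacing $P_j$ by $P_{j+1}$. Its hypothesis holds in both cases:

- If $\chi'(\delta)\ne1$, then $(\delta-1)S=S$ by (S).
- If $\chi'(\delta)=1$, then $\delta$ centralizes $P_j$ by $(*)$, and Lemma 6 supplies $g$.

Thus each batch produces $\lfloor K/(2a)\rfloor$ summands of our choice. Since $K\ge\kappa_i$, the total number is
$$K\Bigl\lfloor\frac K{2JmI}\Bigr\rfloor\Bigl\lfloor\frac K{2a}\Bigr\rfloor\ge\frac{K^3}{16JmIa}=\frac{\nu K^3}{\kappa_i}.$$
This suffices for $\lfloor K^3/\kappa_i\rfloor$ copies of $A'$.

Finally, delete all unused factors, factor out $\ker\chi'\le H$, and enlarge the distinguished set to $C'$. ∎

## 7. Proofs of the main results

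**Proof of Theorem 1.** Put $K_i=\lceil\exp(B(5/4)^i)\rceil$. Since $\log\kappa_i\le e^{o(i)}$, we can choose the constant $B$ so large that $K_i^{1/2}\ge28\kappa_i$ for every $i\ge1$. Then
$$K_i^3/\kappa_i\ge28K_i^{5/2}\ge7K_{i+1}^2.$$
Proposition 7, followed each time by deletion of surplus selectors, gives an infinite chain
$$(A_1^{7K_1^2}\rtimes C_1,C_1)\Rightarrow(A_2^{7K_2^2}\rtimes C_2,C_2)\Rightarrow\cdots\tag{4}$$
in which every arrow has index at least $2$.

To start from an $\ell$-group, apply Lemma 6 with $k=p=\ell$, and with $\sigma$ bounding the orders of the summands of $A_1$. Take one copy of its group $P$ for each summand of $A_1^{7K_1^2}$. Let $G_0$ be the semidirect product of their direct product with $\mu\cong C_1$. This is an $\ell$-group. Lemmas 2 and 6, with the modules twisted as above, give
$$(G_0,\{1\})\Rightarrow(A_1^{7K_1^2}\rtimes C_1,C_1).$$

Set $b=|G_0|$. The pair $(G_0,\{1\})$ is realized by $G=Q=G_0$ and $N=1$. Carry this realization along (4) using Lemma 1. We obtain finite soluble groups $G_j$, with subgroups $N_j\trianglelefteq G_j$ and $Q_j$, such that $|G_j:N_j|=b$ and $|G_j:Q_j|\to\infty$. Every element of $N_j$ is conjugate into $Q_j$.

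Put $U_j=Q_j\cap N_j$. Since $N_j$ is normal, it is the union of the conjugates of $U_j$. Moreover,
$$|N_j:U_j|\ge|G_j:Q_j|/b\longrightarrow\infty.\qquad∎$$

**Proof of Theorem 2.** Let the voters be the cosets of $U_j$ in $G_j$. Every element of $N_j$ fixes a voter. By (BG), for every $n$ there is an admissible rule fixed by $N_j$. Its orbit under the transitive group $G_j$ consists of at most $b$ admissible rules.

For $g\in G_j$, the element $g^b\in N_j$ fixes a voter. Thus $g$ has a cycle whose length is a power of $\ell$, possibly $1$. If $n<\ell$, (BG) therefore applies to all of $G_j$. ∎

**Proof of Corollary 3.** In the derangement graph, $x$ and $y$ are adjacent when $xy^{-1}$ has no fixed point. In the actions just used, the cosets of the image of $N_j$ are independent sets. This proves part 1.

Every finite split embedding problem with abelian kernel over a number field has a proper solution [FJ, §16.4]. The group $G_0$ is built from the trivial group by split extensions with abelian kernel, and each $G_{j+1}$ is built from $G_j$ in the same way. Hence the $G_j$ occur compatibly as Galois groups over $k$.

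By Lemma 1, the fixed fields of the $U_j$ are nested. Their degrees are unbounded. An unramified prime has a degree-one factor in the $j$-th field exactly when its Frobenius class meets $U_j$. This happens exactly when that class lies in $N_j$, that is, when the prime splits completely in the initial $G_0$-extension. Passing to a strictly increasing subsequence proves part 2. ∎

**Scope.** The constant $b$ is enormous, and I have not tried to optimize it. The construction uses infinitely many primes. It does not decide the conjecture for $p$-groups $N$, or Isbell's related conjecture on fair two-alternative games.
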